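# Gelfand–Fuks and Pontryagin classes arising from integrable distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scalar Atiyah classes of an integrable distribution of corank $n$ come from Chern forms whose products vanish above degree $2n$. This vanishing produces secondary classes, indexed by the Gelfand–Fuks cohomology $H^\bullet(W_n)$. We prove that over $\mathbb C$ these classes satisfy no universal linear relation. For every $n$, a single algebraic foliation detects all of them, including all the rigid ones. This solves the injectivity problem for the Bott–Haefliger characteristic map of holomorphic foliations. For real foliations of codimension $q$, we prove that the Pontryagin monomials of the normal bundle are independent up to degree $8q/5$.

**Contents.** 1. Introduction. 2. Secondary classes out of integrable distributions. 3. Holomorphic foliations out of torus actions. 4. Pontryagin classes of real foliations.

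## 1. Introduction

Atiyah's obstruction to holomorphic connections [At] and Molino's obstruction to projectable connections [Mo] are both instances of the Atiyah class of a Lie pair [CSX]. Let $F\subset T_{\mathbb K}M$ be an integrable distribution, where $\mathbb K=\mathbb R$ or $\mathbb C$, and put $B=T_{\mathbb K}M/F$. Chen, Xiang and Xu [CXX] identified the Atiyah, scalar Atiyah and Todd classes of the pair $(T_{\mathbb K}M,F)$ with those of the DG manifold $(F[1],d_F)$.

The scalar Atiyah classes are the leading terms of the Chern character forms of a connection on $B$ extending the Bott representation. If $B$ has rank $n$, products of these forms vanish above degree $2n$ [Bo]. A trivialization of $B$ then gives a *characteristic map* [BH]
$$\chi:\ H^\bullet(W_n)\longrightarrow H^\bullet(M;\mathbb K),$$
where
$$W_n=\Lambda(y_1,\dots,y_n)\otimes \mathbb K[c_1,\dots,c_n]/(\text{degree}>2n),\qquad |c_i|=2i,\quad dy_i=c_i .$$
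By [GF], $H^\bullet(W_n)$ is the continuous cohomology of the Lie algebra of formal vector fields in $n$ variables.

Since the early 1970s, a basic question has been whether these classes are subject to any further universal relation. For holomorphic foliations, it asks whether the universal map
$$H^\bullet(W_n)\longrightarrow H^\bullet(B\overline\Gamma{}^{\mathbb C}_n;\mathbb C)\tag{1.1}$$
is injective. Here $B\overline\Gamma{}^{\mathbb C}_n$ classifies transversely holomorphic Haefliger structures with trivialized normal bundle.

The residues of Baum and Bott [BB] detect the classes of degree $2n+1$, and further classes are obtained from these by changing the trivialization [KT, Laz]. The main difficulty lies in the *rigid* classes, those coming from $H^\bullet(W_{n+1})$, which are constant under deformation [He]. The closest earlier result we know is due to Hurder [Hu1], who proved the independence of a family of rigid classes for holomorphic foliations. A general nontriviality theorem was announced by Fuks [Fu], but to our knowledge no complete proof has appeared. See [Hu2] for a survey.

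Our main result, proved in Section 3, is the following.

**Theorem 1.** *For every $n\ge1$, there exist a smooth complex algebraic variety $M$, a nonsingular algebraic foliation of codimension $n$ on $M$, and a trivialization of its normal bundle, such that*
$$\chi:\ H^\bullet(W_n)\longrightarrow H^\bullet(M;\mathbb C)$$
*is injective. In particular, the universal map (1.1) is injective for every $n$.*

The theorem would follow from the $2n$-connectedness of $B\overline\Gamma{}^{\mathbb C}_n$, which would let the $2n$-skeleton of $BU(n)$ carry a holomorphic Haefliger structure. The connectivity theorems of Landweber and Adachi [La, Ad] reach only about half of this range. We replace $BU(n)$ by the classifying space of a torus $T$. In degrees at most $2n$, this space is approximated by a non-separated quotient $U/T$ of dimension $n$, whose Chern classes form a regular sequence. A retraction argument shows that this information in low degrees forces injectivity in all degrees.

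In the setting of [CXX], the examples can be taken to be closed manifolds.

**Theorem 2.** *For every $n\geq1$, there exist a closed manifold $Z$, an integrable distribution $F\subset T_{\mathbb C}Z$ of corank $n$, and a trivialization of $T_{\mathbb C}Z/F$, for which $\chi$ is injective.*

For real foliations of codimension $q$, there is already a question about the primary classes. Pontryagin monomials of the normal bundle vanish above degree $2q$ by Bott's theorem. They are independent up to degree $q+2$ by Thurston's theorem [Th], and this is the best range of independence we know of. Let $s_m$ be the $m$-th power sum of the squares of the Chern roots, a polynomial of degree $4m$ in the Pontryagin classes. In Section 4 we prove the following.

**Theorem 3.**

1. *For every $m\geq1$, there is a closed manifold with a real foliation of codimension $2m+1$ whose normal bundle has $s_m\ne0$ in real cohomology. Thus, in every odd codimension $q\geq 3$, the Pontryagin character can be nonzero in the highest degree allowed by Bott's theorem.*
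2. *The map $H^{4w}(BO(q);\mathbb R)\to H^{4w}(B\Gamma_q;\mathbb R)$ is injective whenever $q\ge 2w+\lfloor w/2\rfloor$, and in particular whenever $4w\le 8q/5$.*

We do not settle the real analogue of Theorem 1, nor the whole range $8q/5<4w\le 2q$ in Theorem 3. We also do not treat secondary classes that mix holomorphic and antiholomorphic Chern forms.

**Notations.** In Sections 2 and 3, coefficients are complex. We write
$$A=\mathbb C[c_1,\dots,c_n],\qquad A_n=A/A^{>2n},$$
both with zero differential. For a DG $A$-module $N$, let $K(N)=\Lambda(y_1,\dots,y_n)\otimes N$ be its Koszul complex, with $|y_i|=2i-1$ and $dy_i=c_i$. Thus $W_n=K(A_n)$. The functor $K$ preserves $A$-linear homotopies. It also preserves quasi-isomorphisms, as one sees from the finite filtration by the number of factors $y_i$.

A holomorphic foliation $\mathcal F$ on a complex manifold $Y$ is regarded as the integrable distribution $T^{1,0}\mathcal F\oplus T^{0,1}Y$. In this case $B$ is the holomorphic normal bundle.

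## 2. Secondary classes out of integrable distributions

### 2.1. The characteristic map

Let $F\subset T_{\mathbb C}M$ be an integrable distribution of corank $n$. Let $I\subset\Omega^\bullet(M)$ be the ideal generated by the sections of $B^\vee=F^\perp$. Since $B$ has rank $n$, we have $I^{n+1}=0$.

Call a connection $\nabla$ on $B$ *adapted* if it extends the Bott representation, that is,
$$\nabla_V(\operatorname{pr}_B X)=\operatorname{pr}_B[V,X],\qquad V\in\Gamma(F),\ X\in\Gamma(T_{\mathbb C}M).$$
Adapted connections exist and form an affine space.

The Bott representation is flat, so the curvature of an adapted connection has entries in $I$. Its image modulo $I^2$ is the Atiyah cocycle of $(T_{\mathbb C}M,F)$. The Chern forms $c_i(\nabla)$ therefore lie in $I^i$. Modulo $I^{i+1}$, the $i$-th Chern character form represents the $i$-th scalar Atiyah class of [CXX]. We obtain a morphism of DG algebras
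$$f_\nabla:\ A_n\longrightarrow\Omega^\bullet(M),\qquad c_i\longmapsto c_i(\nabla).\tag{2.1}$$

A trivialization $s$ of $B$ defines a flat connection $\nabla^s$. Sending $y_i$ to the Chern–Simons form of $c_i$ for the pair $(\nabla,\nabla^s)$ extends (2.1) to a morphism $W_n\to\Omega^\bullet(M)$. The induced map on cohomology is $\chi$. It depends only on $F$ and the homotopy class of $s$. For holomorphic foliations, it factors through (1.1). See [BH, KT] for these facts.

**Lemma 2.1.** *Let $g:Z\to M$ be a smooth map such that the pull-back map $g^*B^\vee\to T^\vee_{\mathbb C}Z$ is injective at every point. Then the annihilator $F_Z$ of its image is an integrable distribution of corank $n$, with quotient bundle $g^*B$. Adapted connections pull back to adapted connections. If $B$ is trivialized, then $\chi_Z=g^*\circ\chi_M$.*

*Proof.* Let $\omega_1,\dots,\omega_n$ be a local frame of $B^\vee$, and write the dual connection as $\nabla\omega_a=\sum_b\theta_{ab}\otimes\omega_b$. The dual Bott representation is $\nabla_V\omega=\iota_Vd\omega$. Hence $\nabla$ is adapted exactly when
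$$d\omega_a-\sum_b\theta_{ab}\wedge\omega_b\in I^2\qquad\text{for all }a.$$
Pulling back this relation proves both that $F_Z$ is integrable and that $g^*\nabla$ is adapted. The last assertion follows from the naturality of Chern and Chern–Simons forms. ∎

### 2.2. The retraction data

The next lemma is the algebraic part of the proof. Its hypothesis concerns only degrees at most $2n$.

**Lemma 2.2.** *Let $f:A_n\to\Omega$ be a morphism of DG $A$-modules. Let $P$ be a free graded $A$-module with a homogeneous basis in even nonnegative degrees, containing an element $e$ of degree $0$. Suppose that there is a graded $A$-linear map*
$$\psi:P\to H^\bullet(\Omega),\qquad \psi(e)=[f(1)],$$
*which is bijective in degrees $\le2n$. Then $K(f):W_n\to K(\Omega)$ is injective on cohomology.*

*Proof.* The proof has three steps.

*Step 1: a model of $\Omega$.* We construct DG $A$-modules
$$P=P_{2n}\subset P_{2n+1}\subset\cdots,\qquad P_j=P_{j-1}\oplus(A\otimes V^j),$$
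with $V^j$ concentrated in degree $j$. Along with them we construct compatible morphisms $\varphi_j:P_j\to\Omega$ such that
$$H^i(\varphi_j)\text{ is bijective for }i\le j\text{ and injective for }i=j+1.\tag{2.2}$$

Give $P$ the zero differential. Define $\varphi_{2n}$ by choosing cocycles that represent the images under $\psi$ of the basis elements. Then (2.2) holds for $j=2n$, because $P^{2n+1}=0$.

Given $\varphi_{j-1}$, let $V^j=V'\oplus V''$, where
$$V'=\operatorname{coker}H^j(\varphi_{j-1}),\qquad V''=\ker H^{j+1}(\varphi_{j-1}),$$
both placed in degree $j$. On $V'$, put $d=0$, and let $\varphi_j$ be a linear choice of representing cocycles in $\Omega$. On $V''$, let $d$ be a linear choice of representing cocycles in $P_{j-1}$. Then choose $\varphi_j$ linearly on $V''$ so that $d\varphi_j(v)=\varphi_{j-1}(dv)$.

We have $A^0=\mathbb C$ and $A^1=0$, so the only new elements of degree at most $j+1$ are those of $V^j$. Thus the cohomology below degree $j$ is unchanged, and
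$$H^j(P_j)=H^j(P_{j-1})\oplus V',\qquad H^{j+1}(P_j)=H^{j+1}(P_{j-1})/V''.$$
This proves (2.2). Passing to the union, we obtain a quasi-isomorphism $\varphi:P_\infty\to\Omega$.

*Step 2: the retraction.* Define an $A$-linear map $r:P_\infty\to A_n$ by sending $e$ to $1$. Send the other basis elements of $P$, and all the spaces $V^j$, to zero.

The differential vanishes on $P$. For $v\in V^j$, the element $dv$ has degree $j+1\ge2n+2$, and $A_n$ is zero in that degree. Hence $r\circ d=0$, so $r$ is a morphism of DG modules.

*Step 3: conclusion.* Let $\varepsilon:G\to A_n$ be a semifree resolution. Morphisms out of a semifree module lift through quasi-isomorphisms up to homotopy [FHT, Proposition 6.4]. So there is a morphism $g:G\to P_\infty$ with $\varphi g$ homotopic to $f\varepsilon$.

The $A$-linear endomorphism $H(rg)H(\varepsilon)^{-1}$ of $A_n$ sends $1$ to
$$H(r)H(\varphi)^{-1}[f(1)]=H(r)[e]=1.$$
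It is therefore the identity. Thus $rg$ is a quasi-isomorphism, and so is $K(r)K(g)$. It follows that $K(g)$ is injective on cohomology.

Finally, $K(f)K(\varepsilon)$ is homotopic to $K(\varphi)K(g)$, and both $K(\varepsilon)$ and $K(\varphi)$ are quasi-isomorphisms. Hence $K(f)$ is injective on cohomology. ∎

### 2.3. A criterion for injectivity

Let $F\subset T_{\mathbb C}Y$ be an integrable distribution of corank $n$, and let $\pi:M\to Y$ be the frame bundle of $B$. By Lemma 2.1, $M$ carries an integrable distribution with quotient bundle $\pi^*B$, which has a tautological trivialization. The Chern classes of $B$ make $H^\bullet(Y)$ an $A$-algebra.

**Proposition 2.3.** *Let $R$ be a graded $A$-algebra which is free over $A$, with a homogeneous basis in even nonnegative degrees containing $1$. Suppose that there is a morphism of graded $A$-algebras $R\to H^\bullet(Y)$ which is bijective in degrees $\le2n$. Then*
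$$\chi:H^\bullet(W_n)\to H^\bullet(M)$$
*is injective.*

*Proof.* Choose an adapted connection $\nabla$ on $Y$, and compute $\chi$ with $\pi^*\nabla$. The characteristic morphism factors as
$$W_n=K(A_n)\xrightarrow{\ K(f_\nabla)\ }K(\Omega^\bullet(Y))\xrightarrow{\ \tau\ }\Omega^\bullet(M).$$
Here $\tau$ is $\pi^*$ on $\Omega^\bullet(Y)$ and sends $y_i$ to its Chern–Simons form.

On each fibre of $\pi$, these forms restrict to free generators of the exterior algebra $H^\bullet(GL_n(\mathbb C))$. By comparison of Leray spectral sequences, $\tau$ is a quasi-isomorphism. This is the classical Chevalley model of a principal bundle [GHV, Chapter IX].

The first arrow is injective on cohomology by Lemma 2.2, applied with $P=R$ and $e=1$. ∎

## 3. Holomorphic foliations out of torus actions

We now construct a foliation satisfying the hypothesis of Proposition 2.3. The construction is modelled on the quotient presentation of toric varieties [Cox] and on the associated foliations [MV]. The difference is that we keep *all* points with finite stabilizer, so that the quotient is in general far from separated.

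### 3.1. The weights

Let $T=(\mathbb C^*)^n$, and let $R=\mathbb C[t_1,\dots,t_n]$ with $|t_j|=2$. We identify the characters of $T$ with the integral linear forms in the $t_j$. For a positive integer $N$, define $2n$ characters
$$\lambda_i=Nt_i,\qquad \lambda_{n+i}=\sum_{j=1}^n i^{\,j}\,t_j\qquad(1\le i\le n).$$
Write $e_k$ for the $k$-th elementary symmetric polynomial.

**Lemma 3.1.** *For $N$ sufficiently large, the following hold.*

1. *Any $n$ of the forms $\lambda_1,\dots,\lambda_{2n}$ are linearly independent.*
2. *The homomorphism $A\to R$ given by $c_k\mapsto e_k(\lambda_1,\dots,\lambda_{2n})$ makes $R$ a free graded $A$-module, with a homogeneous basis containing $1$.*

*Proof.* Up to sign and a power of $N$, the determinant of any $n$ of the forms is a minor of the matrix $(i^{\,j})_{1\le i,j\le n}$. The empty minor is $1$. A minor of size $a\geq1$ is nonzero, because a nonzero real polynomial with at most $a$ monomials has fewer than $a$ positive roots, by Descartes' rule of signs. This proves (1).

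As $N\to\infty$, we have
$$N^{-k}e_k(\lambda_1,\dots,\lambda_{2n})\longrightarrow e_k(t_1,\dots,t_n)$$
uniformly on the unit sphere of $\mathbb C^n$. The polynomials $e_1(t),\dots,e_n(t)$ have no common zero on this sphere. So for large $N$, the only common zero of $e_1(\lambda),\dots,e_n(\lambda)$ is the origin.

These $n$ polynomials are therefore a homogeneous system of parameters of $R$. Since $R$ is Cohen–Macaulay, it is free over the polynomial ring they generate. Any homogeneous basis of $R/(e_1(\lambda),\dots,e_n(\lambda))$ lifts to a basis of $R$ over that ring, and we may include $1$ in it. This proves (2). ∎

Fix such an $N$ from now on.

### 3.2. The foliation

Let $T$ act diagonally on $\mathbb C^{2n}$ through the characters $\lambda_1,\dots,\lambda_{2n}$, and put
$$U=\{z\in\mathbb C^{2n}:\ \text{at least $n$ coordinates of $z$ are nonzero}\}.$$
We use two properties of $U$.

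- The infinitesimal action $\xi\mapsto(\lambda_i(\xi)z_i)_i$ of $\mathfrak t=\operatorname{Lie}T$ is injective at every $z\in U$, by Lemma 3.1(1). So the orbits form a nonsingular foliation of codimension $n$, with tangent bundle $\mathcal D\cong U\times\mathfrak t$.
- The complement of $U$ is a finite union of linear subspaces of real codimension $2n+2$. So $U$ is $2n$-connected.

Let $T$ act on $E=(\mathbb C^{n+1}\setminus0)^n$ by scaling each factor. This action is free, with quotient $S=(\mathbb P^n)^n$. A character $\lambda$ defines an associated line bundle $L_\lambda$ on $S$. The assignment $t_j\mapsto c_1(L_{t_j})$ gives
$$H^\bullet(S)=R/(t_1^{n+1},\dots,t_n^{n+1}).$$
Define
$$Y=(E\times U)/T,\qquad p:Y\to S .$$
Thus $Y$ is a Zariski open subset of the vector bundle $\bigoplus_iL_{\lambda_i}$, and $p$ is a locally trivial fibration with fibre $U$.

The distribution $TE\oplus\mathcal D$ on $E\times U$ is involutive and invariant under the diagonal action of $T$. It contains the tangent spaces of the diagonal orbits. Hence it descends to a nonsingular algebraic foliation $\mathcal F$ of codimension $n$ on $Y$.

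**Proposition 3.2.** *The homomorphism $R\to H^\bullet(S)\xrightarrow{p^*}H^\bullet(Y)$ is bijective in degrees $\le2n$. It sends $e_k(\lambda_1,\dots,\lambda_{2n})$ to the $k$-th Chern class of the normal bundle $B$ of $\mathcal F$.*

*Proof.* The relations $t_j^{n+1}$ have degree $2n+2$, so $R\to H^\bullet(S)$ is bijective in degrees $\le2n$. The same holds for $p^*$, because the fibre of $p$ is $2n$-connected.

On $U$ there is a $T$-equivariant exact sequence
$$0\to U\times\mathfrak t\to U\times\mathbb C^{2n}\to TU/\mathcal D\to0,$$
where $T$ acts trivially on $\mathfrak t$. Pulling it back to $E\times U$ and descending to $Y$ gives
$$0\to\mathcal O_Y^{\oplus n}\to\bigoplus_{i=1}^{2n}p^*L_{\lambda_i}\to B\to0 .$$
Hence $c(B)=\prod_i(1+\lambda_i)$. ∎

### 3.3. Proof of Theorem 1

Let $M$ be the frame bundle of $B$ over $Y$. It is a smooth algebraic variety of dimension $2n(n+1)$. The pull-back of $\mathcal F$ is a nonsingular algebraic foliation of codimension $n$, with a tautological trivialization of its normal bundle.

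Lemma 3.1(2) and Proposition 3.2 verify the hypothesis of Proposition 2.3. Therefore $\chi:H^\bullet(W_n)\to H^\bullet(M;\mathbb C)$ is injective. Since $\chi$ factors through the universal map (1.1), that map is injective as well. ∎

### 3.4. Application: proof of Theorem 2

Let $M$ be as above, and exhaust it by compact connected submanifolds with boundary, of codimension zero. The cohomology of $M$ is the inverse limit of their cohomologies, and $H^\bullet(W_n)$ is finite-dimensional. So one of them, $M_0$, has the property that
$$H^\bullet(W_n)\to H^\bullet(M)\to H^\bullet(M_0)$$
is injective.

Let $Z$ be the double of $M_0$. It is a closed manifold of dimension $d=4n(n+1)$. The folding map $Z\to M_0$ is a retraction, so it is injective on cohomology. Thus $g^*\circ\chi_M$ is injective for every smooth map $g:Z\to M$ homotopic to the folding map.

It remains to choose $g$ satisfying the hypothesis of Lemma 2.1. This hypothesis says that, at every $z\in Z$, the complex-linear extension
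$$T_zZ\otimes\mathbb C\longrightarrow B_{g(z)}$$
of $\operatorname{pr}_B\circ\,dg_z$ is surjective.

The real tangent space of $M$ surjects onto $B$. Hence the map sending a $1$-jet at $z$ to the above complex $n\times d$ matrix is a submersion. The matrices of rank less than $n$ form finitely many submanifolds, each of real codimension at least
$$2(d-n+1)>d .$$
By Thom's jet transversality theorem, a generic $g$ in the given homotopy class avoids them all. Lemma 2.1 now gives an integrable distribution on $Z$ for which $\chi_Z=g^*\circ\chi_M$ is injective. ∎

## 4. Pontryagin classes of real foliations

The examples in this section also come from a torus action. One circle factor is now twisted by a foliated circle bundle in the sense of [KT]. All cohomology in this section has real coefficients.

### 4.1. The foliation

Fix $m\ge1$ and put $k=2m-1$. Let $\Sigma=(\mathbb R/\mathbb Z)^k\times(\mathbb R/\mathbb Z)^k$, with coordinates $(u,v)$. Choose a principal circle bundle $P\to\Sigma$ with a connection whose Chern form is
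$$\sum_{j=1}^k du_j\wedge dv_j .$$
This form vanishes on the span of the vector fields $\partial/\partial u_j$. The horizontal lift $\mathcal H\subset TP$ of that span is therefore integrable. It is invariant under the circle action and has corank $k+1$.

Let $G=U(1)\times U(1)$ act on
$$\widetilde X=P\times S^{4m+1}\times S^3\subset P\times\mathbb C^{2m+1}\times\mathbb C^2$$
by
$$(a,b)\cdot(p,x,z_1,z_2)=(pa^{-1},\ bx,\ abz_1,\ b^2z_2).$$
The action is free. Let $X_m=\widetilde X/G$, a closed manifold.

Let $\zeta$ be the vector field on $S^3$ generated by $(z_1,z_2)\mapsto(bz_1,b^2z_2)$. It is $G$-invariant and nowhere zero. The distribution
$$D=\mathcal H\oplus TS^{4m+1}\oplus\mathbb R\zeta$$
is integrable, $G$-invariant and of corank $k+3$. It contains the generator of the second circle.

The generator $\eta$ of the first circle preserves $D$. It is nowhere tangent to $D$, because its component in $TP$ is vertical and nonzero. Hence $D'=D\oplus\mathbb R\eta$ is integrable, $G$-invariant, and contains the tangent spaces of the $G$-orbits. It descends to a foliation on $X_m$ of codimension
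$$k+2=2m+1 .$$
Denote its normal bundle by $\nu$.

### 4.2. Proof of Theorem 3

*Proof of (1).* Let $c$ and $h$ be the first Chern classes of the line bundles on $\Sigma\times\mathbb P^{2m}$ associated with the characters $a$ and $b$. Up to sign, $c$ is the class of $\sum du_j\wedge dv_j$, and $h$ is the hyperplane class. In particular,
$$c^k\ne0,\qquad c^{k+1}=0 .$$
The manifold $X_m$ is the unit sphere bundle of $L_1\oplus L_2$ over $\Sigma\times\mathbb P^{2m}$, where $c_1(L_1)=c+h$ and $c_1(L_2)=2h$.

There is a $G$-equivariant exact sequence on $\widetilde X$,
$$0\to TS^3/\mathbb R\zeta\to T\widetilde X/D'\to\mathbb R^k\to0,$$
whose last map is $(dv_1,\dots,dv_k)$. Adding the radial line and $\mathbb R\zeta$ to $TS^3/\mathbb R\zeta$ gives $\mathbb C^2$, equivariantly. So $\nu$ is stably isomorphic to the real bundle underlying the pull-back of $L_1\oplus L_2$. Consequently
$$s_m(\nu)=(c+h)^{2m}+(2h)^{2m}.\tag{4.1}$$

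The Euler class of $L_1\oplus L_2$ is $2h(h+c)$. By the Gysin sequence, $H^\bullet(X_m)$ contains the ring
$$H^\bullet(\Sigma)[h]\big/\big(h^{2m+1},\ h(h+c)\big).$$
The first relation follows from the second, since $h^{2m+1}=c^{2m}h$ and $c^{2m}=0$. This ring is therefore free over $H^\bullet(\Sigma)$, with basis $1,h$.

From $h^2=-ch$ we get
$$h^{2m}=-c^{2m-1}h,\qquad (c+h)^{2m}=c^{2m-1}(c+h)=c^{2m-1}h .$$
Substituting in (4.1) gives
$$s_m(\nu)=(1-4^m)\,c^kh\neq0 .$$
This proves (1).

*Proof of (2).* Put $q_1=2$, and $q_m=2m+1$ for $m\ge2$. We claim that for each $m$ there is a class
$$z_m\in H_{4m}(B\Gamma_{q_m})\qquad\text{with}\qquad\langle s_m,z_m\rangle\ne0 .$$
For $m\ge2$, this follows from (1). For $m=1$, we use Thurston's theorem [Th] that the homotopy fibre of $B\Gamma_q\to BO(q)$ is $(q+1)$-connected. With $q=2$, it shows that $s_1=p_1$ is nonzero in $H^4(B\Gamma_2)$.

Let $\rho=(\rho_1,\dots,\rho_r)$ be a partition of $w$. At most $\lfloor w/2\rfloor$ of its parts exceed $1$, so
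$$\sum_i q_{\rho_i}\le 2w+\lfloor w/2\rfloor\le q .$$
Take the product of the corresponding Haefliger structures, and multiply by a Euclidean space to reach codimension $q$. The class $z_{\rho_1}\times\dots\times z_{\rho_r}$ then maps to a class $z_\rho\in H_{4w}(B\Gamma_q)$.

Since $q\ge2w$, the products $s_\mu=s_{\mu_1}s_{\mu_2}\cdots$, indexed by the partitions $\mu$ of $w$, form a basis of $H^{4w}(BO(q))$. We conclude with the triangularity argument familiar from cobordism theory [MS, §16].

Each $s_j$ is additive under direct sums. So $\langle s_\mu,z_\rho\rangle$ is a sum over the ways of distributing the parts of $\mu$ among the $r$ factors, with total $\rho_i$ in the $i$-th factor. It vanishes if $\mu$ has fewer parts than $\rho$, or if $\mu$ has the same number of parts and $\mu\ne\rho$. For $\mu=\rho$, it is a positive integer multiple of
$$\prod_i\langle s_{\rho_i},z_{\rho_i}\rangle\ne0 .$$
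When partitions are ordered by their number of parts, the matrix $(\langle s_\mu,z_\rho\rangle)$ is thus triangular with nonzero diagonal. Hence the classes $s_\mu$ are linearly independent in $H^{4w}(B\Gamma_q)$. ∎
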